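\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\ee}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
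\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Approximate controllability of the 3D Navier--Stokes and Euler
systems by a one-dimensional force via a linear test}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes and Euler systems on the 3D torus with a control
force $a(t)\ee(x)$, in which only the real amplitude $a$ can be chosen. We
construct trigonometric polynomials $\ee$ for which both systems are globally
approximately controllable in small time. The amplitude is an affine function
of the difference between the target and the initial state, and it does not
depend on the viscosity. The proof combines a linear test along almost closed
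Euler trajectories with an iteration that turns controllability up to one
fixed accuracy into controllability up to any accuracy.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This paper is about the number of controls needed to steer an incompressible
fluid on $\T^3=\R^3/2\pi\Z^3$. The velocity $u$ and the pressure $p$ obey the
Navier--Stokes (NS) system
\[
\p_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=h+\eta,\qquad \operatorname{div}u=0 .
\]
We allow any $\nu\ge0$, so the Euler system is included. The force $h$ is given
on $J_T=[0,T]$, and the control $\eta$ has values in a finite-dimensional space
$\HH$ of trigonometric polynomials. In the space $H$ of divergence-free fields
with zero mean, the Cauchy problem reads
\begin{equation}\label{NS}
\dot u+\nu Lu+B(u)=h+\eta,\qquad u(0)=u_0 .
\end{equation}
Let $E_N\subset H$ consist of the fields whose Fourier frequencies satisfy
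$|\ell|\le N$. Nersesyan~\cite{N20} proved that, for $\nu>0$ and $\HH=E_2$,
problem~\eqref{NS} is approximately controllable in small time by controls that
are affine in the initial state and the target. We show that this can be
achieved with $\dim\HH=1$, the least possible value.

\begin{mt}
There is a trigonometric polynomial $\ee\in H$ such that the line $\HH=\R\ee$
has the following property. For small $\de>0$ there are a function
$\zeta_\de\in C_0^\infty((0,\de),\HH)$ and a continuous linear operator of
finite rank $R_\de:H\to C_0^\infty((0,\de),\HH)$ such that, for any integer
$k\ge3$, any $\nu\ge0$, $h\in L^2(J_T,H^k)$ and $u_0,u_1\in H^k$,
problem~\eqref{NS} with the control
\begin{equation}\label{control}
\eta_\de=R_\de(u_1-u_0)+\zeta_\de
\end{equation}
has a solution $u\in C(J_\de,H^k)$ when $\de$ is small enough, and
\[
u(\de)\to u_1\quad\text{in $H^k$ as $\de\to0^+$}.
\]
The convergence is uniform for $u_0,u_1$ in a compact subset of $H^k$ and for
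$\nu,h$ in bounded sets. For every sufficiently large $N$, the set of such
profiles $\ee$ has non-empty interior in $E_N$.
\end{mt}

Thus $\ee$, $R_\de$ and $\zeta_\de$ are independent of $\nu$, $h$ and $k$. The
result follows from a criterion for general $\HH$, stated in
Section~\ref{S2}. The criterion also covers the space $\HH_0(\KK)$ of all fields
in $H$ with frequencies in a finite symmetric set $\KK\subset\Z^3\setminus\{0\}$
that generates the group $\Z^3$, for instance $E_1$. These are the sharp spaces
that the linear test of~\cite{N20} does not reach; see Remark~2.4 there. The
affine structure can also be kept in a prescribed time
(cf.~\cite[Remark~1.5]{N20}).

\begin{corollary*}
Let $\HH,k,\nu,h$ be as above. For any $\e>0$ and any compact set
$\mathcal C\subset H^k$, there is a continuous affine map of finite rank
$(u_0,u_1)\mapsto\eta\in C_0^\infty((0,T),\HH)$ such that, for all
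$u_0,u_1\in\mathcal C$, the solution of~\eqref{NS} exists on $J_T$ and
$\|u(T)-u_1\|_k<\e$.
\end{corollary*}

The control of fluids by finitely many modes goes back to Agrachev and
Sarychev~\cite{AS05,AS06}. Their method was carried over to the 3D NS system by
Shirikyan~\cite{S06} and to the 3D Euler system by Nersisyan~\cite{Ni10}. The
smallest control spaces on $\T^3$ that we know of in the literature have
dimension six~\cite{N15,HMW}. Degenerate forces that are also localised in space
were studied on $\T^2$ by Nersesyan and Rissel~\cite{NR}, and Buffe, Duca and
Parada~\cite{BDP} control the NS system on $\T^3$ with 24 localised profiles. In
bounded domains with $\nu>0$, Huang, Huang, Liu and Zhuo~\cite{HHLZ} obtain
semiglobal stabilisation with the optimal number of profiles whenever that
number is at least two; one of their profiles is a stationary Euler flow. The
``scalar controls'' of~\cite{CL,HLZZ} are of a different kind: they have one
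non-zero component, which is an arbitrary function of $(t,x)$ in the control
region.

The difficulty with one control is a sign. Fast oscillations of the amplitude
move the state in the direction $-B(\ee)$, but not in the direction $+B(\ee)$.
If $B(\ee)=0$, the line $\R\ee$ is invariant for the Euler system with $h=0$. So
the usual saturation procedure does not start. Coron's return
method~\cite{C92,C96}, which underlies~\cite{N20}, asks for a controlled Euler
trajectory from rest to rest, and the conditions of~\cite{N20} fail for every
line (Remark~\ref{R:line}).

Our proof has three parts. First, we show that the reference trajectory only has
to return \emph{almost} to rest, with an error smaller than all negative powers
of its size. Running it backwards and then forwards, as in~\cite{C92}, cancels
the leading viscous term. Second, we construct such trajectories by iteration.
Suppose that the control can imitate the addition of any field of $E_N$, up to a
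small error in an analytic norm. The Agrachev--Sarychev mechanism extends this
to $E_{4N}$ with a larger error. We remove the part of the error lying in
$E_{4N}$ exactly, and what remains is an exponentially small Fourier tail. This
gives a much better imitation on $E_{2N}$. Third, we start the iteration with a
shear flow perturbed by small waves of high frequency. Transport by the shear
rotates the phases of the waves, which makes them available with both signs.

Several tools are borrowed. To avoid a loss of derivatives, the iteration uses
the Lagrangian form of the Euler system due to Ebin and Marsden~\cite{EM}; its
analyticity is known from~\cite{Sh,In}, see also~\cite{CKV}. The idea of
improving approximate ``gates'' by means of themselves comes from KAM theory and
from the Solovay--Kitaev algorithm (cf.~\cite{BG}). Low modes are produced from
fast waves in the spirit of~\cite{DS}. The degree of our profile is large and we
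do not compute it. We do not know whether a generic profile would do.

Section~\ref{S1} contains the linear test, Section~\ref{S2} the iteration, and
Section~\ref{S3} the construction of the profile.

\subsection*{Notation}

$H$ is the space of real divergence-free fields in $L^2(\T^3)$ with zero mean,
with norm $\|\cdot\|$. The orthogonal projections onto $H$ and $E_N$ are $\Pi$
and $P_N$. We write $(\cdot,\cdot)_k$ and $\|\cdot\|_k$ for the Sobolev scalar
product and norm, and $H^k=H^k(\T^3,\R^3)\cap H$. We set $L=-\Delta$ and
\[
B(a,b)=\Pi(a\cdot\nabla b),\quad B(a)=B(a,a),\quad Q(a,b)=B(a,b)+B(b,a).
\]

\smallskip\noindent
A \emph{mode} is a field $\phi=\re(ae^{i\ell\cdot x})\in H$. Every mode
satisfies $B(\phi)=0$.

\smallskip\noindent
$\HH,E,E'$ denote finite-dimensional subspaces of $H$ consisting of
trigonometric polynomials, and $E_\CC$ is the complexification of $E$. Affine
and bilinear maps are extended to complexifications without change of notation.

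\smallskip\noindent
$\Sigma_\sigma=\{z\in\CC^3:|\im z|<\sigma\}$. A periodic holomorphic function on
$\Sigma_\sigma$ has Fourier coefficients
$|\hat f_\ell|\le e^{-\sigma|\ell|}\sup_{\Sigma_\sigma}|f|$. By the
\emph{identity theorem} we mean that a holomorphic map on a connected open subset
of a complexified Banach space is determined by its values on a non-empty open
set of real points.

\smallskip\noindent
$a_\de\prec b_\de$ means that $a_\de=O(\de^{-\gamma}b_\de)$ as $\de\to0^+$ for
every $\gamma>0$.

\section{Linear test along almost closed trajectories}\label{S1}

\subsection{Stability estimate}

We use the classical local theory of~\eqref{NS} for $\nu\ge0$ and $k\ge3$; see
\cite{K72,KL} and~\cite[Chapter~17]{T}. For $u_0\in H^k$ and a force in
$L^2(J_T,H^k)$ there is a unique local solution, continuous in $H^k$. It depends
continuously on the data, and it can be continued as long as its $H^k$ norm
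stays bounded.

An \emph{impulsive solution} is a right-continuous function $w:J_1\to H$ with
$w(0)=0$ that has jumps in $\HH$ (possibly zero) at finitely many times
$0<t_1<\dots<t_n\le1$ and is a smooth solution of $\dot w+B(w)=0$ between them.
Let $X_t$ be the flow of $w$, and let $\RR(t):v(0)\mapsto v(t)$ be the resolving
operator of
\[
\dot v+Q(w,v)=0 .
\]
It is an isomorphism of every $H^k$. Put
\[
A_k(w)=\sup_{t\in J_1}\Big(\|w(t)\|_{k+2}+\|X_t-\id\|_{k+3}
+\|\RR(t)\|_{\LL(H^k)}+\|\RR(t)^{-1}\|_{\LL(H^k)}\Big).
\]
The next result will give stability with constants that are polynomial in
$A_k(w)$. A direct use of Gronwall's inequality would give exponential ones,
which are too large for us.

\begin{proposition}\label{P:stab}
For $k\ge3$ there is $C=C(k)$ with the following property. Let $A=A_k(w)$,
$t\in J_1$ and $Z=\RR(1)\RR(t)^{-1}$. Then, for smooth $z\in H$ and smooth
divergence-free $b$ of any mean,
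\[
|(ZB(b,z),Zz)_k|\le CA^C\|b\|_k\|Zz\|_k^2,\qquad
(ZLz,Zz)_k\ge-CA^C\|Zz\|_k^2 .
\]
\end{proposition}

\begin{proof}
{\it Step 1. Commutators.} Write $\p_b=b\cdot\nabla$ and $C_b=[\Pi,\p_b]$. The
symbol of $\Pi$ satisfies $|\ell|\,|\Pi_m-\Pi_\ell|\le C\min(|\ell|,|m-\ell|)$.
Since $k>5/2$, Young's inequality for Fourier coefficients gives
$\|C_bf\|_k\le C\|b\|_k\|f\|_k$ for all vector fields $f$. Let $B_b=B(b,\cdot)$
and $[w,b]=\p_wb-\p_bw$, and let $M$ be multiplication by the matrix $Dw$. On
smooth fields in $H$ we have $Q(w,\cdot)=B_w+\Pi M$ and
\begin{align*}
[B_w,B_b]-B_{[w,b]}&=C_w(1-\Pi)C_b-C_b(1-\Pi)C_w,\\
[\Pi M,B_b]&=\Pi\big(MC_b+C_bM-(\p_bDw)\big).
\end{align*}
Hence $\mathcal E_b=[Q(w,\cdot),B_b]-B_{[w,b]}$ has norm at most $CA\|b\|_k$ in
$\LL(H^k)$.

{\it Step 2. Conjugation.} Let $b(s)$ be the push-forward of $b$ by the
volume-preserving map $X_s\circ X_t^{-1}$. It is divergence-free, solves
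$\dot b+[w,b]=0$, and satisfies $\|b(s)\|_k\le CA^C\|b\|_k$. We have
\[
\frac{\mathrm d}{\mathrm ds}\big(\RR(s)^{-1}B_{b(s)}\RR(s)\big)
=\RR(s)^{-1}\mathcal E_{b(s)}\RR(s).
\]
Integrating over $[t,1]$, we find that $ZB_bZ^{-1}-B_{b(1)}$ has norm at most
$CA^C\|b\|_k$ in $\LL(H^k)$. The first assertion now follows from Kato's
inequality $|(B(a,y),y)_k|\le C\|a\|_k\|y\|_k^2$, valid for divergence-free $a$.

Taking $b$ constant, we see that $D_j=Z\p_jZ^{-1}$ satisfies
$|(D_jy,y)_k|\le K\|y\|_k^2$ with $K=CA^C$. By polarisation,
\[
(D_j^2y,y)_k\le-\|D_jy\|_k^2+2K\|D_jy\|_k\|y\|_k\le K^2\|y\|_k^2 .
\]
As $ZLZ^{-1}=-\sum_jD_j^2$, the second assertion follows.
\end{proof}

\subsection{Formulation and proof}

The test consists of two conditions on $\HH$.
\begin{itemize}
\item[(C$_1$)] {\sl For small $\de>0$ there is an impulsive solution $w=w_\de$
such that $A_k(w)\prec1$ and $\|w(1)\|_k\prec\de^2$ for every $k\ge3$.}
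\item[(C$_2$)] {\sl There are numbers $N=N(\de)\to\infty$ with $N\prec1$, and
linear maps $g_i:E_N\to\HH$ attached to the jump times of $w_\de$, such that for
every $k\ge3$, uniformly in $\xi\in E_N$,}
\[
\sum_i\|g_i\xi\|\prec\|\xi\|,\qquad
\Big\|\sum_i\RR(1)\RR(t_i)^{-1}g_i\xi-\xi\Big\|_k\prec\de\|\xi\| .
\]
\end{itemize}

\begin{theorem}\label{T:test}
Under {\rm(C$_1$)} and {\rm(C$_2$)}, the space $\HH$ has the property stated in
the Main Theorem. More precisely, for small $\de$ the control~\eqref{control}
gives
\begin{equation}\label{quant}
\|u(\de)-P_Nu_1\|_k\le\|u_0-P_Nu_0\|_k+C\de^{1/3},
\end{equation}
uniformly for $u_0,u_1\in H^k$, $\nu\ge0$ and $h\in L^2(J_T,H^k)$ in bounded
sets.
\end{theorem}

\begin{proof}
{\it Step 1. The reference trajectory.} For $t\in[-1,1]$ set
\[
W(t)=\operatorname{sgn}(t)\,w(|t|),\qquad Z(t)=\RR(1)\RR(|t|)^{-1}.
\]
The function $W$ solves the Euler system between its jumps, which lie in $\HH$.
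Moreover $Z(\pm1)=I$ and
$\frac{\mathrm d}{\mathrm dt}(Zv)=Z(\dot v+Q(W,v))$ for any smooth $v$. Let
$\xi=P_N(u_1-u_0)$, and let $v$ solve
\[
\dot v+Q(W,v)=-\nu LW,\qquad v(-1)=P_Nu_0,
\]
with jumps $g_i\xi$ at the times $t_i$. The function $Z(t)LW(t)$ is odd, so its
integral vanishes. Therefore $v(1)=P_Nu_0+\sum_iZ(t_i)g_i\xi$, and for every
$m\ge3$
\begin{equation}\label{v}
\sup_t\|v(t)\|_m\prec1,\qquad \|v(1)-P_Nu_1\|_m\prec\de .
\end{equation}

{\it Step 2. The control.} Let $\lambda=2/\de$, and let $j(t)\in\HH$ be the jump
part of $\lambda W+v$, with $j(-1)=0$. Replace each unit step occurring in $j$
by a smooth monotone step equal to $0$ near $-1$ and to $1$ near $1$. Call the
result $\tilde j$, and put $d=\tilde j-j$, so that $d(\pm1)=0$. The smooth steps
can be chosen independently of $\xi$ and so sharp that
$\int_{-1}^1\|d\|^2\dd t\le\de^2(1+\|\xi\|)^2$. Define
\[
\eta_\de(t)=\frac{\mathrm d}{\mathrm dt}\,\tilde j(\lambda t-1),\qquad t\in J_\de .
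\]
This control has the form~\eqref{control} and does not involve $\nu$, $h$ or $k$.

{\it Step 3. The remainder.} By the local theory, it is enough to prove a priori
bounds for smooth $u_0$ and $h$. Write
\[
u\big((1+t)/\lambda\big)=\lambda W(t)+y(t),\qquad y=v+d+z .
\]
Then $z$ is continuous, $z(-1)=u_0-P_Nu_0+\lambda w(1)$, and
\begin{gather*}
\dot z+Q(W,z)+\lambda^{-1}\big(B(y,z)+B(z,v+d)+\nu Lz\big)=f,\\
f=-Q(W,d)+\lambda^{-1}\big(h((1+t)/\lambda)-B(v+d)-\nu L(v+d)\big).
\end{gather*}
All norms on $\HH$ are equivalent, and $\int_0^\de\|h\|_k\dd t=O(\de^{1/2})$.
Hence $\int_{-1}^1\|f\|_k\dd t\prec\de^{1/2}$. By Proposition~\ref{P:stab}, the
function $\mathcal N=\|Zz\|_k$ satisfies
\[
\dot{\mathcal N}\le K\de\,(1+\|d\|+\mathcal N)\,\mathcal N+K\|f\|_k,\qquad K\prec1 .
\]
As long as $\mathcal N\le\mathcal N(-1)+1$, the integral of the right-hand side
is $O(\de^{1/3})$. So for small $\de$ the solution exists up to $t=1$, and
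$\|z(1)\|_k\le\|z(-1)\|_k+C\de^{1/3}$. Since $u(\de)=\lambda w(1)+v(1)+z(1)$,
estimate~\eqref{quant} follows from~\eqref{v} and (C$_1$). Finally, $P_N\to I$
uniformly on compact subsets of $H^k$.
\end{proof}

\begin{corollary}\label{C:fixed}
Under {\rm(C$_1$)} and {\rm(C$_2$)}, the Corollary of the Introduction holds
for $\HH$.
\end{corollary}

\begin{proof}
Take $\tau=T/n$ so small that, for $1\le j\le n$, the uncontrolled solution
starting from $0$ at time $(j-1)\tau$ exists up to time $j\tau$. Let $y_j$ be its
final value. We apply time translates of the control $R_\de y+\zeta_\de$, with
$y=-u_0$ on $[0,\de]$, with $y=-y_j$ on $[j\tau,j\tau+\de]$ for $1\le j<n$, and
with $y=u_1-y_n$ on $[T-\de,T]$. Elsewhere $\eta=0$. This control is affine in
$(u_0,u_1)$.

By~\eqref{quant}, if the state at the beginning of one of these intervals tends
to $a$ in $H^k$ as $\de\to0$, then the state at its end tends to $a+y$. Using
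continuous dependence on the remaining intervals, we obtain successively
$u(j\tau+\de)\to0$ for $0\le j<n$, then $u(T-\de)\to y_n$ and $u(T)\to u_1$. All
limits are uniform for $u_0,u_1\in\mathcal C$.
\end{proof}

\begin{remark}\label{R:line}
The test in~\cite{N20} requires a controlled Euler solution with $w(0)=w(T)=0$
and $Lw(t)\in\HH$. If $\HH=\R\ee$, then $w=\alpha(t)f$ with $f=L^{-1}\ee$, and
$\dot\alpha f+\alpha^2B(f)\in\R\ee$. Unless $\alpha\equiv0$, integration in time
gives $B(f)\in\R Lf$. Since $B(f)\perp f$, we get $B(f)=0$, and then $f\in\R\ee$.
In either case the linearised system cannot leave $\R\ee$.
\end{remark}

\section{Proof of the Main Theorem}\label{S2}

Here we reduce (C$_1$) and (C$_2$) to one approximation property, which concerns
finitely many modes and a fixed accuracy.

\subsection{More general formulation}

{\it Lagrangian coordinates.} Let $\XX=H^3(\T^3,\CC^3)$. A state is a pair
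$(Y,V)\in\XX^2$, where $X=\id+Y$ is the position of the particles and $V$ is
their velocity. With $\langle Y\rangle$ the mean of $Y$, put
\[
\|Y\|_*=|\im\langle Y\rangle|+C_0\|Y-\langle Y\rangle\|_3,\qquad
\OO=\{\|Y\|_*<1\}.
\]
Define $\nabla_Y=(DX)^{-\top}\nabla$ and
$\LL_Yf=\nabla_Y\cdot\nabla_Yf+\int f\det DX\dd x$. The operator $\LL_0$ is an
isomorphism from $H^3(\T^3)$ to $H^1(\T^3)$. We fix $C_0$ so large that
$\sup|\im Y|\le\|Y\|_*$ and that, for $\|Y\|_*<2$, we have $|DY|\le1/2$ and both
$(DX)^{-1}\in H^2(\T^3)$ and $\LL_Y^{-1}$ are given by uniformly convergent
Neumann series. Then
\[
S(Y,V)=\LL_Y^{-1}\nabla_Y\tr\big[(DV(DX)^{-1})^2\big]
\]
is a holomorphic map $\OO\times\XX\to\XX$, quadratic in $V$. It is bounded,
together with its derivatives, when $V$ is bounded. Let $F_\tau$ be the local
flow of the ODE $\dot Y=V$, $\dot V=S(Y,V)$.

Put $\Gamma(u)=\Delta^{-1}\nabla\tr[(Du)^2]$. For smooth real $Y\in\OO$ and $u$,
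the chain rule gives
\begin{equation}\label{Gamma}
S(Y,u\circ X)=\Gamma(u)\circ X .
\end{equation}
If $u$ is a trigonometric polynomial, this extends to complex $u$ and $Y\in\OO$
by the identity theorem. Along a smooth real trajectory of $F_\tau$, the Eulerian
velocity $u=V\circ X^{-1}$ solves
\begin{equation}\label{ambient}
\p_tu+u\cdot\nabla u=\Gamma(u).
\end{equation}
For $u\in H$ we have $u\cdot\nabla u-\Gamma(u)=B(u)$. By uniqueness, the
solutions of~\eqref{ambient} that start in $H$ are the Euler solutions.

For $0<\sigma\le1$ we use the norm
\[
|f|_\sigma=C_1\sum_\ell(1+|\ell|)^5e^{\sigma|\ell|}|\hat f_\ell| .
\]
The absolute constant $C_1\ge1$ is chosen so that the map
$Y\mapsto f\circ X\in\XX$ and its first two derivatives are bounded by
$|f|_\sigma$ on $\{\|Y\|_*<\sigma\}$.

\medskip
{\it Words.} The \emph{kick} by a field $\xi$ is the map
$K_\xi(Y,V)=(Y,V+\xi\circ X)$. It adds $\xi$ to the Eulerian velocity. A
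\emph{word} is a finite succession of kicks by elements of $\HH_\CC$ and of
\emph{flights} $F_\tau$, $\tau>0$. It is \emph{real} if its kicks are real. It is
\emph{defined} at a state if the position stays in $\OO$ along the whole
trajectory, and we denote the resulting holomorphic map by the same letter. An
\emph{initial segment} is the word stopped after a kick or during a flight. With
$\mathsf D_\lambda(Y,V)=(Y,\lambda V)$, words have the following properties.
\begin{itemize}
\item[(a)] For $\lambda\ge1$, the \emph{rescaling}
$\mathsf D_\lambda G\,\mathsf D_\lambda^{-1}$ of a word $G$ is a word. Its kicks
are multiplied by $\lambda$ and its durations are divided by $\lambda$.
\item[(b)] The word $G$ read in the opposite order is
$\widetilde G=\mathsf D_{-1}G^{-1}\mathsf D_{-1}$.
\item[(c)] Words commute with the maps
$(Y,V)\mapsto(z+Y(\cdot+z),V(\cdot+z))$, $z\in\R^3$. In particular, they take
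smooth states to smooth states.
\item[(d)] Let $G$ be a real word defined at all $(Y,0)$ with $\|Y\|_*<\sigma$.
Then there are holomorphic maps $\Phi,r$ on $\Sigma_\sigma$, with $\Phi-\id$ and
$r$ periodic, such that
\begin{equation}\label{rest}
G(Y,0)=(\Phi\circ X-\id,\ r\circ X),\qquad\|Y\|_*<\sigma .
\end{equation}
The same is true in a family of words whose kicks are holomorphic in a parameter
from a ball centred at $0$ and are real for real parameters.
\end{itemize}
Properties (a)--(c) are checked on each kick and flight. For (d), let
$(\Phi(z),r(z))$ be the value at $x=0$ of $G(z,0)$, where $z\in\Sigma_\sigma$ is
regarded as a constant function. By (c), formula~\eqref{rest} holds at $Y=0$.
By~\eqref{Gamma}, composing a real trajectory on the right with a smooth
diffeomorphism near the identity gives a trajectory again. So~\eqref{rest} holds
for small real $Y$. The identity theorem, applied at each fixed $x$, gives the
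general case.

\begin{definition}
Let $0<\sigma\le1/4$ and $\DD_\sigma=\{\|Y\|_*<\sigma,\ \|V\|_3<1\}$. An
\emph{$(E,\sigma,\e)$-gate} for $\HH$ is a family of words $G_\xi$, indexed by
$\xi\in E_\CC$ with $|\xi|_\sigma<1$, such that:
\begin{itemize}
\item the sequence of kicks and flights and the durations do not depend on
$\xi$, while the values of the kicks are holomorphic in $\xi$ and real for
real $\xi$;
\item each $G_\xi$ is defined on $\DD_\sigma$, and
$\|G_\xi-K_\xi\|_{\XX^2}\le\e$ there;
\item there is a number $A\ge1$, called the \emph{cost}, that bounds for all
$\xi$ the total duration, the sum of the $L^2$ norms of the kicks and, for every
initial segment $\Psi$, the norms on $\DD_\sigma$ of the velocity component of
$\Psi$ and of $(D\Psi)^{\pm1}$.
\end{itemize}
We call $\HH$ \emph{$(\sigma_*,\e)$-saturating} if it has an
$(E_{12},\sigma,\e)$-gate with $\sigma\ge\sigma_*$.
\end{definition}

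Rescaling by $\lambda\ge1$ multiplies the quantities that enter the cost by at
most $\lambda$.

\begin{theorem}\label{T:crit}
For any $\sigma_*\in(0,1/4]$ there is $\e_*>0$ such that every
$(\sigma_*,\e_*)$-saturating space satisfies {\rm(C$_1$)} and {\rm(C$_2$)}.
\end{theorem}

It is essential that $\e_*$ depends neither on $\HH$ nor on the cost.

\begin{theorem}\label{T:sat}
There is $\sigma_*>0$ such that the following holds for every $\e>0$.
\begin{itemize}
\item[(i)] For all sufficiently large $N$, there is a non-empty open set of
$\ee\in E_N$ for which $\R\ee$ is $(\sigma_*,\e)$-saturating.
\item[(ii)] If a finite symmetric set $\KK\subset\Z^3\setminus\{0\}$ generates
$\Z^3$, then $\HH_0(\KK)$ is $(\sigma_*,\e)$-saturating.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of the Main Theorem and the Corollary]
Take $\sigma_*$ from Theorem~\ref{T:sat} and $\e=\e_*$ from
Theorem~\ref{T:crit}. Then Theorem~\ref{T:test} and Corollary~\ref{C:fixed}
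apply to all the spaces in (i) and (ii).
\end{proof}

Theorem~\ref{T:sat} is proved in Section~\ref{S3}, and Theorem~\ref{T:crit} in
the rest of this section. In the next two subsections all constants are absolute.

\subsection{Enlarging a gate}

The first lemma is a quantitative form of the Agrachev--Sarychev extension.

\begin{lemma}\label{L:enl}
Let $\HH$ have an $(E,\sigma,\e)$-gate of cost $A$. Let $M\ge2/\sigma$ and
$\sigma'=\sigma-1/M$. Suppose that $\xi_0,\dots,\xi_J:E'\to E$ are affine maps,
$J\le M$, and
\begin{equation}\label{repr}
\zeta=\xi_0(\zeta)-\sum_{j=1}^JB(\xi_j(\zeta)),\qquad
\max_{0\le j\le J}|\xi_j(\zeta)|_\sigma\le M
\end{equation}
for $\zeta\in E'_\CC$ with $|\zeta|_{\sigma'}<1$. There is $C_2\ge1$ such that,
if $\e'=C_2M^4\sqrt\e\le1$, then $\HH$ has an $(E',\sigma',\e')$-gate of cost
$A/\e$.
\end{lemma}

\begin{proof}
Put $\tau=\sqrt\e$, $\lambda=16M^2/\tau$ and $\phi_j=\xi_j(\zeta)/(4M)$. Consider
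the words
\[
\Theta_0=G_{\xi_0(\zeta)/\lambda},\qquad
\Theta_j=G_{-\phi_j}F_\tau G_{\phi_j}\quad(1\le j\le J).
\]
If $C_2$ is large, they are defined for $\|Y\|_*<\sigma-1/(4M)$ and
$\|V\|_3<1/2$. Let $V_j=V+\phi_j\circ X$. Up to $O(\tau^2)$, the state after the
first two factors of $\Theta_j$ is $(Y+\tau V_j,V_j+\tau S(Y,V_j))$. The final
velocity is therefore $V+\tau S(Y,V_j)-\tau(D\phi_j\circ X)V_j+O(\tau^2)$.
By~\eqref{Gamma},
\[
\Theta_j(Y,V)=\big(Y+O(\tau),\ V-\tau B(\phi_j)\circ X+O(\tau^2+\tau\|V\|_3)\big).
\]
The map $Y\mapsto B(\phi_j)\circ X
=(D\phi_j\circ X)(\phi_j\circ X)-S(Y,\phi_j\circ X)$ is bounded and Lipschitz
with absolute constants. In particular $\Theta_j-I=O(\tau)$, and this also holds
for $j=0$.

Now start from $\|Y\|_*<\sigma'$, $\|V\|_3<1/\lambda$, and apply
$\Theta_0,\dots,\Theta_J$ in turn. The states between the factors remain within
$O(M\tau)$ of $(Y,0)$. Adding the increments and using~\eqref{repr}, we get
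\[
\Theta_J\cdots\Theta_0(Y,V)
=\big(Y+O(M\tau),\ V+\lambda^{-1}\zeta\circ X+O(M^2\tau^2)\big).
\]
After rescaling by $\lambda$, this word is $O(M^4\tau)$-close to $K_\zeta$ on
$\DD_{\sigma'}$.

At the states visited, Cauchy's estimate gives $D\Theta_j=I+O(M\tau)$ and
$DG_{\pm\phi_j}=DK_{\pm\phi_j}+O(M\e)$. So every initial segment is a map whose
differential and its inverse are bounded by $C$, followed by at most one initial
segment of some $G_\xi$. The cost is thus at most $CMA\lambda\le A/\e$.
\end{proof}

Let $p=\ell+m$, where $\ell,m\in\Z^3$ satisfy
\begin{equation}\label{pair}
n=\ell\times m\ne0,\qquad|\ell|\ne|m| .
\end{equation}
For $a\perp\ell$ and $b\perp m$ we have
$Q(ae^{i\ell\cdot x},be^{im\cdot x})
=i\Pi[((a\cdot m)b+(b\cdot\ell)a)e^{ip\cdot x}]$. In particular,
\begin{equation}\label{modes}
\begin{aligned}
Q\big(ne^{i\ell\cdot x},(n\times m)e^{im\cdot x}\big)&=-i|n|^2\,n\,e^{ip\cdot x},\\
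Q\big((n\times\ell)e^{i\ell\cdot x},(n\times m)e^{im\cdot x}\big)
&=i|n|^2\,\frac{|m|^2-|\ell|^2}{|p|^2}\,(n\times p)\,e^{ip\cdot x}.
\end{aligned}
\end{equation}
The vectors $n$ and $n\times p$ form an orthogonal basis of $p^\perp$. Taking real
and imaginary parts, we see that every mode of frequency $p$ is a linear
combination of fields $Q(\phi,\psi)$, with $\phi,\psi$ modes of frequencies
$\ell,m$. This leads to representations of the form~\eqref{repr}, because any two
modes satisfy
\begin{equation}\label{QB}
cQ(\phi,\psi)=-B(\phi-c\psi).
\end{equation}

\begin{lemma}\label{L:double}
There is $c_0\ge1$ such that~\eqref{repr} can be satisfied with $E=E_N$ and
$E'=E_{2N-6}$ whenever $N\ge12$ and $M\ge\max(N^{c_0},2/\sigma)$.
\end{lemma}

\begin{proof}
Let $0<|p|\le2N-6$. With $m=p-\ell$, condition~\eqref{pair} excludes only the
points $\ell$ of a line and of a plane. Two planes cannot cover a
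$3\times3\times3$ block of lattice points, so we can choose $\ell$ with
$|\ell-p/2|\le3$. Then $|\ell|,|m|\le N$ and $|\ell|+|m|\le|p|+6$. The integers
$|n|^2$ and $|m|^2-|\ell|^2$ are non-zero. Hence~\eqref{modes} gives
$\zeta=\sum_jc_j(\zeta)Q(\phi_j,\psi_j)$, with $O(N^3)$ terms, modes normalised
by $|\phi_j|_\sigma=|\psi_j|_\sigma=1$, and real linear forms $c_j$ satisfying
\[
|c_j(\zeta)|\le N^C\max_pe^{\sigma|p|}|\hat\zeta_p|
\le N^Ce^{2N/M}|\zeta|_{\sigma'} .
\]
It remains to use~\eqref{QB}.
\end{proof}

\subsection{Correcting a gate}

\begin{proposition}\label{P:corr}
Let $N$ be sufficiently large, let $\sigma\ge2N^{-1/2}$, and let $G$ be an
$(E_{4N},\sigma,N^{-10})$-gate of cost $A$.
\begin{itemize}
\item[(i)] There is a holomorphic map $\theta$ from the ball $|\xi|_\sigma<1/2$ of
$(E_{4N})_\CC$ to the unit ball, real for real $\xi$, such that the Eulerian
velocity produced from rest by $G_{\theta(\xi)}$ is $\xi+\rho(\xi)$. Here
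$\rho(\xi)$ is holomorphic in $\xi$, has no frequencies with $|\ell|\le4N$, and
\begin{equation}\label{tail}
|\widehat{\rho(\xi)}_\ell|\le e^{-(\sigma-1/N)|\ell|}.
\end{equation}
\item[(ii)] There is an $(E_{2N},\sigma-N^{-1/2},Ce^{-\sqrt N/2})$-gate of cost
$e^{3\sqrt N}A$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1. Removing the low frequencies of the error.} Let $\Phi_\chi,r_\chi$
be the maps that (d) associates with $G_\chi$. From their definition,
\[
|\Phi_\chi-\id|+|r_\chi-\chi|\le CN^{-10}\quad\text{on }\Sigma_\sigma .
\]
By Cauchy's estimate and the contraction principle, each
$z\in\Sigma_{\sigma-1/N}$ has a unique preimage under $\Phi_\chi$ within distance
$1/(2N)$, and this preimage is holomorphic in $(z,\chi)$. The field
$u_\chi=r_\chi\circ\Phi_\chi^{-1}$ satisfies
\begin{equation}\label{uchi}
|u_\chi-\chi|\le CN^{-10}\ \text{ on }\Sigma_{\sigma-1/N},\qquad
r_\chi=u_\chi\circ\Phi_\chi\ \text{ on }\Sigma_{\sigma-2/N}.
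\end{equation}
For real $\chi$ it is the Eulerian velocity produced from rest, so it lies in $H$.
Hence $u_\chi\in H_\CC$ for all $\chi$. By~\eqref{uchi}, the holomorphic map
$\chi\mapsto P_{4N}u_\chi-\chi$ is bounded by $CN^{-2}$ in the norm
$|\cdot|_\sigma$ on the unit ball. Cauchy's estimate and the contraction
principle now solve $P_{4N}u_\chi=\xi$ for $|\xi|_\sigma<1/2$. The solution
$\chi=\theta(\xi)$ is holomorphic, real for real $\xi$, and satisfies
$|\theta(\xi)-\xi|_\sigma\le CN^{-2}$. Since
$\rho(\xi)=(1-P_{4N})(u_\chi-\chi)$, estimate~\eqref{tail} follows
from~\eqref{uchi}. This proves (i).

{\it Step 2. The new word.} Set
\[
\sigma'=\sigma-N^{-1/2},\quad\sigma''=\sigma'+1/N,\quad
\lambda=e^{5\sqrt N/2},\quad\beta=e^{-\sqrt N/2}.
\]
Take $\zeta\in(E_{2N})_\CC$ with $|\zeta|_{\sigma'}<1$, and let
$\xi=\zeta/\lambda$. Then, using~\eqref{tail},
\begin{equation}\label{sizes}
|\xi|_\sigma\le\beta,\qquad|\xi|_{\sigma''}\le C/\lambda,\qquad
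|\rho(\xi)|_{\sigma''}\le N^Ce^{-4\sqrt N}\le\beta/\lambda .
\end{equation}
Let $G^0=G_{\theta(0)}$. We claim that, for $\|Y\|_*<\sigma'$ and
$\|V\|_3<1/\lambda$,
\begin{equation}\label{claim}
G_{\theta(\xi)}\widetilde{G^0}(Y,V)
=\big(Y+O(\beta),\ V+\xi\circ X+O(\beta/\lambda)\big).
\end{equation}
Rescaling by $\lambda$ then gives the accuracy stated in (ii).

{\it Step 3. Proof of~\eqref{claim}.} We have $G^0-I=O(N^{-2})$ on $\DD_\sigma$.
Hence $DG^0-I=O(N^{-1})$ for $\|Y\|_*<\sigma''$, $\|V\|_3<1/2$. By the contraction
principle, there is a state $(Y',V')$ within $O(N^{-2})$ of $(Y,-V)$ such that
$G^0(Y',V')=(Y,-V)$. By (b), the word $\widetilde{G^0}$ is defined at $(Y,V)$ and
takes it to $(Y',-V')$. Keep $Y'$ fixed and write
\[
G_{\theta(\xi)}(Y',V'')=\big(\mathsf y(V'',\xi),\mathsf v(V'',\xi)\big).
\]
The maps $\mathsf y-Y'$ and $\mathsf v$ are holomorphic and bounded by an absolute
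constant for $\|V''\|_3<1$, $|\xi|_\sigma<1/2$. They satisfy $\mathsf y(V',0)=Y$
and $\mathsf v(V',0)=-V$. By~\eqref{rest} and~\eqref{uchi},
\begin{equation}\label{v0}
\mathsf v(0,\xi)=(\xi+\rho(\xi))\circ(\id+\mathsf y(0,\xi)).
\end{equation}
As $\mathsf y(0,0)=Y+O(N^{-2})$, we get $\|\mathsf v(0,0)\|_3\le\beta/\lambda$
from~\eqref{sizes}. Therefore
\[
\|V'\|_3\le2\|\mathsf v(V',0)-\mathsf v(0,0)\|_3\le4/\lambda .
\]
It follows that $\mathsf y(-V',\xi)$ and $\mathsf y(0,\xi)$ both equal
$Y+O(\beta)$. Then~\eqref{sizes} and~\eqref{v0} give
$\mathsf v(0,\xi)=\xi\circ X+O(\beta/\lambda)$. Finally, by Taylor's formula,
\[
\mathsf v(-V',\xi)+\mathsf v(V',0)=\mathsf v(0,\xi)+\mathsf v(0,0)
+O\big(\|V'\|_3(\|V'\|_3+|\xi|_\sigma)\big).
\]
Hence $\mathsf v(-V',\xi)=V+\xi\circ X+O(\beta/\lambda)$, which
proves~\eqref{claim}.

The initial segments of $\widetilde{G^0}$ are the maps
$\mathsf D_{-1}\Psi(G^0)^{-1}\mathsf D_{-1}$, where $\Psi$ is an initial segment
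of $G^0$. Since $DG^0$ is close to $I$, the cost of the new gate is at most
$C\lambda A\le e^{3\sqrt N}A$.
\end{proof}

\subsection{Checking Conditions (C$_1$) and (C$_2$)}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
{\it Step 1. Iteration.} Let $b$ be a large absolute constant, let $N_0$ be large
depending on $b$ and $\sigma_*$, and put $N_n=2^nN_0$. We construct
$(E_{N_n},\sigma_n,N_n^{-b})$-gates of cost $A_n$ with
\begin{equation}\label{ind}
\sigma_0\ge\tfrac34\sigma_*,\qquad\sigma_{n+1}\ge\sigma_n-2N_n^{-1/2},\qquad
A_{n+1}\le e^{4\sqrt{N_n}}A_n .
\end{equation}
For large $N_0$ these inequalities imply $\sigma_n\ge\sigma_*/2$ and
$A_n\le A_0e^{10\sqrt{N_n}}$.

The gate with $n=0$ comes from finitely many applications of
Lemmas~\ref{L:enl} and~\ref{L:double} with a large $M$, followed by restriction
to $E_{N_0}$. The number of applications and $M$ depend only on $\sigma_*$. This
determines $\e_*$.

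Suppose that the $n$-th gate is given, and write $N=N_n$. Apply the two lemmas
three times with $M=(8N)^{c_0}$. We reach $E_{8N-42}\supset E_{4N}$, with radius
$\sigma_n-3/M$, cost at most $N^{3b}A_n$, and accuracy at most
$(C_2M^4)^2N^{-b/8}$. We fix $b$ so that the last number is at most $N^{-10}$ for
all $N\ge12$. Proposition~\ref{P:corr}(ii) then gives the next gate
and~\eqref{ind}, since $Ce^{-\sqrt N/2}\le(2N)^{-b}$ for $N\ge N_0$.

{\it Step 2. Choice of the trajectory.} From now on constants may depend on
$\sigma_*$ and $A_0$. Given a small $\de$, choose $n$ with
$N_n\le|\log\de|^{3/2}<2N_n$. Let $G$ be the gate to which
Proposition~\ref{P:corr} was applied at stage $n$, with radius $\sigma$ and cost
$A$. Then $A\le Ce^{11\sqrt{N_n}}\prec1$. By~\eqref{tail},
\begin{equation}\label{small}
\sup_{|\xi|_\sigma<1/2}\|\rho(\xi)\|_k\le C_ke^{-\sigma_*N_n}\prec\de^2
\quad\text{for every }k .
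\end{equation}
Let $\bar w$ be the Eulerian velocity along the real word $G_{\theta(0)}$, started
at $(0,0)$. We merge consecutive kicks, and we add an initial period of rest so
that the total duration is $2A$. Then $w(t)=2A\,\bar w(2At)$ is an impulsive
solution, and $w(1)=2A\rho(0)$. The flow and the operators $\RR$ of $w$ are those
of $\bar w$, up to the change of time.

{\it Step 3. Condition {\rm(C$_1$)}.} Let $\Psi$ be an initial segment of
$G_{\theta(0)}$, with maps $\Phi,r$ as in (d). We have $|r|\le CA$ on
$\Sigma_\sigma$, and $\Phi-\id$ is the time integral of $r$. By Cauchy's
estimates, all Sobolev norms of $\Phi^{\pm1}-\id$ and of
$\bar w=r\circ\Phi^{-1}$ are bounded polynomially in $A$.

Let $\mathcal T(z)=D\Psi(z,0)\in\LL(\XX^2)$ for $z\in\Sigma_\sigma$. The operators
$\mathcal T(z)^{\pm1}$ are holomorphic in $z$ and bounded by $A$. For real $z$,
property (c) gives
\[
\big(\mathcal T(0)^{\pm1}f\big)(\cdot+z)=\mathcal T(z)^{\pm1}\big(f(\cdot+z)\big).
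\]
Differentiating up to $k-3$ times at $z=0$, we obtain
$\|\mathcal T(0)^{\pm1}f\|_k\le C_kA\|f\|_k$.

Let $(y_0,v_0)$ be a smooth real variation of the initial state, and let
$(y_1,v_1)=\mathcal T(0)(y_0,v_0)$. The corresponding variation of the Eulerian
velocity is
\[
v=v_1\circ\Phi^{-1}-D\bar w\,(y_1\circ\Phi^{-1}).
\]
As a function of time, it has no jumps and solves the linearisation
of~\eqref{ambient} with initial value $v_0$, whatever $y_0$ is. This linear
equation is a transport equation with a bounded perturbation. It is therefore
uniquely solvable in both directions of time, and on $H^k$ its resolving operator
is $\RR$. Taking $y_0=0$ bounds $\RR$ in $\LL(H^k)$ polynomially in $A$. Taking
$(y_1,v_1)=(0,v\circ\Phi)$ does the same for $\RR^{-1}$. Thus $A_k(w)\prec1$, and
(C$_1$) follows from~\eqref{small}.

{\it Step 4. Condition {\rm(C$_2$)}.} Let $a_i(\xi)$ be the kicks of
$G_{\theta(\xi)}$, and put $g_i=Da_i(0)$. Differentiating the final velocity
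$\xi+\rho(\xi)$ at $\xi=0$ gives
\[
\sum_i\RR(1)\RR(t_i)^{-1}g_i\xi=\xi+D\rho(0)\xi .
\]
By Cauchy's estimate and~\eqref{small}, we have
$\sum_i\|g_i\xi\|\le2A|\xi|_\sigma$ and $\|D\rho(0)\xi\|_k\prec\de^2|\xi|_\sigma$.
Restrict to $\xi\in E_{N(\de)}$ with $N(\de)=|\log\de|^{1/2}$. There
$|\xi|_\sigma\prec\|\xi\|$, and (C$_2$) follows.
\end{proof}

\section{Saturation property}\label{S3}

We now prove Theorem~\ref{T:sat}. Call a vector \emph{horizontal} if its third
component vanishes. For a non-zero horizontal $\ell\in\Z^3$ and a periodic entire
function $\gamma$, put $\ell^\perp=(-\ell_2,\ell_1,0)$ and
\[
\{\gamma,\ell\}=\gamma(x_3)\,\ell^\perp e^{i\ell\cdot x},\qquad
U=(\cos x_3,\sin x_3,0).
\]
These fields lie in $H_\CC$. They are horizontal, so no derivative in $x_3$
occurs when $Q$ is computed. We have $\Gamma(U)=0$ and
\begin{align}
Q(U,\{\gamma,\ell\})&=\{i(U\cdot\ell)\gamma,\ell\},\label{QU}\\
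Q(\{\gamma,\ell\},\{\gamma',\ell'\})&=\Pi\big[i(\ell^\perp\cdot\ell')\,
\gamma\gamma'\,(\ell'-\ell)^\perp e^{i(\ell+\ell')\cdot x}\big].\label{QW}
\end{align}
Let $g\in H$ be a finite sum of fields $\{\gamma,\ell\}$ in which every $\gamma$
is a trigonometric polynomial. For $s\in\CC$, let $g^s$ be obtained by
multiplying each term by $e^{isU\cdot\ell}$. By~\eqref{QU},
$\p_sg^s=Q(U,g^s)$. Fix $s_0\in(0,1/2]$ so that $\|Y+sU\circ X\|_*\le1/2$
whenever $\|Y\|_*\le1/4$ and $|s|\le2s_0$.

The next lemma describes what the profile $U+\kappa g$ can do when $\kappa$ is
small. The positivity of $\mu_\xi$ reflects the sign constraint discussed in the
Introduction.

\begin{lemma}\label{L:shear}
Let $\sigma\le1/4$, and let $\xi\mapsto\mu_\xi$ be an affine map from $E$ to
$C([-s_0,s_0],\R)$. Suppose that, for all $\xi\in E_\CC$ with $|\xi|_\sigma\le1$,
\begin{equation}\label{mu}
\re\mu_\xi>0\ \text{ on }[-s_0,s_0],\qquad
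\Big|\xi+\int_{-s_0}^{s_0}\mu_\xi(s)\,\p_sg^s\dd s\Big|_\sigma\le\e .
\end{equation}
Then, for small $\kappa>0$, the line spanned by $\ee=U+\kappa g$ has an
$(E,\sigma,2\e)$-gate. If $\ee\in E_N$, the same holds for all profiles in a
neighbourhood of $\ee$ in $E_N$.
\end{lemma}

\begin{proof}
{\it Step 1. The limit $\kappa\to0$.} Let $\alpha(t)$ be a compactly supported
step function on $\R_+$ with fixed jump times $t_i$. We assume that its jumps
$\alpha_i$ are bounded holomorphic functions of $\xi$, real for real $\xi$. We
also assume that $s(t)=\int_0^t\alpha$ satisfies $|s(t)|\le2s_0$ and vanishes for
large $t$. Consider the word with kicks $\alpha_i(U+\kappa g)$ at the times $t_i$.

For $\kappa=0$, its trajectory from $(Y,0)$ is
$(Y+s(t)U\circ X,\ \alpha(t)U\circ X)$, by~\eqref{Gamma} and because the third
component of the position does not move. This trajectory ends at $(Y,0)$. By
Gronwall's inequality, the word is defined, and its trajectory stays close to
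this one, for $(V,\kappa)$ in a complex neighbourhood of zero. The neighbourhood
is uniform for $\|Y\|_*<\sigma$ and $|\xi|_\sigma<1$. We claim that the final
state is
\begin{equation}\label{expand}
\big(Y+O(\varkappa),\ V+\kappa f\circ X+O(\varkappa^2)\big),\qquad
\varkappa=\|V\|_3+|\kappa|,
\end{equation}
where
\[
f=\sum_i\alpha_i\,g^{s(t_i)}=-\int\alpha(t)^2\,\p_sg^s\big|_{s=s(t)}\dd t .
\]
By Cauchy's estimates, only the linear term of the velocity needs to be
identified. By the identity theorem and density, we may take the data real and
smooth. The reference Eulerian velocity is then $\alpha(t)U$. Its first variation
solves $\dot v+\alpha(t)\mathcal Av=0$, with initial value $V\circ X^{-1}$ and
jumps $\kappa\alpha_ig$. Here
$\mathcal Av=U\cdot\nabla v+v\cdot\nabla U-D\Gamma(U)v$ generates a group, and
$e^{s\mathcal A}g=g^s$. So $e^{s(t)\mathcal A}v(t)$ is constant between the
jumps, and the final value of $v$ is $V\circ X^{-1}+\kappa f$. This
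proves~\eqref{expand}. Consequently the word rescaled by $1/\kappa$ converges to
$K_f$ as $\kappa\to0^+$, uniformly on $\DD_\sigma$ and in $\xi$.

{\it Step 2. Choice of $\alpha$.} Approximate the integral in~\eqref{mu}, within
$\e/4$ in the norm $|\cdot|_\sigma$, by a Riemann sum
$\sum_{j\ge1}b_j^2\,\p_sg^s|_{s=s_j}$. Here $b_j=(\mu_\xi(s_j)\Delta s)^{1/2}$ is
holomorphic in $\xi$ and real for real $\xi$, since $\re\mu_\xi>0$. Let $\tau>0$
be small. For each $j$ in turn, move $s$ from $0$ to $s_j$ with
$\alpha=\pm\tau$. Then take $\alpha=b_j/\tau$ and $\alpha=-b_j/\tau$, each for a
time $\tau^2/2$, and return to $s=0$ with $\alpha=\mp\tau$. This gives
$f=-\sum_jb_j^2\,\p_sg^s|_{s=s_j}+O(\tau)$, so $|f-\xi|_\sigma\le3\e/2$ for small
$\tau$.

Now take $\kappa$ so small that the rescaled word is within $7\e/4$ of $K_\xi$.
Its trajectories from $\DD_\sigma$ have bounded velocities and stay in
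$\{\|Y\|_*\le3/4\}$. By Gronwall's inequality the cost is finite. For the same
reason, a small change of $\ee$ in $E_N$, with the same amplitudes, changes the
word uniformly by less than $\e/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sat}{\rm(i)}]
{\it Step 1. Reduction.} Write each $p\in\Z^3$ with $0<|p|\le12$ as $\ell+m$,
where~\eqref{pair} holds and $\ell_1\ell_3m_1m_3\ne0$. This only requires $\ell$
to avoid finitely many planes. Let $E'$ be spanned by the modes with these
frequencies $\ell,m$. By~\eqref{modes}, \eqref{QB} and Lemma~\ref{L:enl}, it is
enough to obtain gates for $E'$ of arbitrarily good accuracy, with radius bounded
from below.

If $p_3\ne0$, the projection of the horizontal plane to $p^\perp$ is onto. So $E'$
has a basis
\[
\zeta_r=\re\Pi(b_re^{ip_r\cdot x}),\qquad b_r\in\CC^2\times\{0\},
\]
in which the horizontal part $m_r$ of each $p_r$ is non-zero.

Cover the circle of the variable $x_3$ by open arcs $I_1,\dots,I_P$ with the
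following property. To each arc correspond two linearly independent horizontal
vectors $q\in\Z^3$, parallel to no $m_r$, such that $U\cdot q\ge3$ on the arc. Fix
a smooth partition of unity subordinate to this cover, discarding arcs whose
function is zero. Fix also an integer $\varrho\ge\max|q|+2$.

We use three parameters: a large integer $\Lambda$, a radius $\sigma$ that is
small depending on $\Lambda$, and an integer $n$ that is large depending on both.
\emph{The constants $C$ and those implied by $O(\cdot)$ below depend on none of
them.} Factors that depend on $\Lambda$ and $\sigma$ and grow polynomially in $n$
are absorbed into $C^n$. Put $\vartheta=e^{-\Lambda s_0^2}$.

{\it Step 2. The waves.} Fej\'er means of the partition of unity give real
trigonometric polynomials $a_\iota$, depending on $\Lambda$, with
$\sum_\iota a_\iota=1$ and $\max_\R|a_\iota|\ge1/C$. If the means have high order
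and $\sigma$ is small, then in the strip $|\im x_3|<2\sigma$
\begin{equation}\label{cut}
|a_\iota|\le2,\qquad|a_\iota|\le\vartheta\ \text{ where }\re x_3\notin I_\iota .
\end{equation}
Each monomial in the expansion of $(\sum_\iota a_\iota)^{2Pn}$ is divisible by
some $a_\iota^{2n}$. Hence
\begin{equation}\label{one}
1=\sum_\iota a_\iota^{2n}\tilde a_\iota,
\end{equation}
with trigonometric polynomials $\tilde a_\iota$ bounded by $C^n$ in the strip.

Let $j=1,\dots,J$ enumerate the quadruples $(r,\pm,\iota,q)$, where $q$ is one of
the two vectors attached to $I_\iota$. Put
\[
\ell_j=n\Lambda\varrho^jq,\qquad
d_j=i(\ell_j^\perp\cdot m_r)(m_r-2\ell_j)^\perp .
\]
For the two indices $j$ with given $(r,\pm,\iota)$, the vectors $n^{-2}d_j$ have
linearly independent limits as $n\to\infty$. So $\pm b_r=\sum c_jd_j$, the sum
being over these two indices, with $|c_j|\le1$. Define
\[
\phi_j=\{a_\iota^n,\ell_j\},\qquad
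\psi_j=\{c_ja_\iota^n\tilde a_\iota e^{i(p_r-m_r)\cdot x},\,m_r-\ell_j\},\qquad
W_j=\phi_j+\overline{\psi_j}.
\]
By~\eqref{QW}, $Q(\phi_j,\overline{\phi_j})=Q(\psi_j,\overline{\psi_j})=0$.
Therefore
\[
B(\re W_j)+B(\im W_j)=\tfrac12Q(W_j,\overline{W_j})=\re Q(\phi_j,\psi_j)
=\re\Pi\big(a_\iota^{2n}\tilde a_\iota\,c_jd_j\,e^{ip_r\cdot x}\big).
\]
By~\eqref{one}, the sum of these fields over all $j$ with given $(r,\pm)$ is
$\pm\zeta_r$. Since $(1+y/4)^2-(1-y/4)^2=y$, every $\zeta=\sum_ry_r\zeta_r$ can be
written as
\begin{equation}\label{low}
\zeta=-\sum_j\Big[B\big((1\mp y_r/4)\re W_j\big)+B\big((1\mp y_r/4)\im W_j\big)\Big],
\end{equation}
where $r$ and the sign are those of $j$.

Let $E$ be spanned by the fields $\re W_j$ and $\im W_j$, and put
$g=\sum_j(W_j+\overline{W_j})$. The field $W_j$ is a sum of two terms
$\{\gamma,\ell\}$, with $\ell=\ell_j$ and $\ell=\ell_j-m_r$. For small $\sigma$ we
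have $|e^{\pm i\ell\cdot z}|\le e^n$ on $\Sigma_{2\sigma}$. By~\eqref{cut}, each
term of $W_j$ and of $\overline{W_j}$ is then
\begin{equation}\label{terms}
O(C^n)\ \text{ on }\Sigma_{2\sigma},\qquad
O(C^n\vartheta^n)\ \text{ on }\Sigma_{2\sigma}\cap\{\re x_3\notin I_\iota\}.
\end{equation}
In particular, \eqref{low} is a representation of the form~\eqref{repr} with
$M=C^n$.

Write $\xi\in E_\CC$ as $\sum_j(\xi_j^+W_j+\xi_j^-\overline{W_j})$. The horizontal
frequency $\ell_j$ occurs only in $\phi_j$, and $-\ell_j$ occurs only in
$\overline{\phi_j}$. Since $\max_\R|a_\iota^n|\ge C^{-n}$, the coefficients are
uniquely determined and $|\xi_j^\pm|\le C^n|\xi|_\sigma$.

{\it Step 3. Separation of the waves.} Passing from $g$ to
$-\int_{-s_0}^{s_0}\mu\,\p_sg^s\dd s$ multiplies each term $\{\gamma,\ell\}$ by
\[
\FF\mu(\omega)=-i\omega\int_{-s_0}^{s_0}\mu(s)e^{i\omega s}\dd s,\qquad
\omega=U(x_3)\cdot\ell .
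\]
We have $U(x+iy)=\cosh y\,U(x)+i\sinh y\,U'(x)$. Hence, for small $\sigma$ and
large $n$, all terms of $g$ satisfy
\begin{equation}\label{omega}
|\im\omega|\le n,\qquad|\omega|\le2^n\qquad\text{on }\Sigma_{2\sigma}.
\end{equation}
If in addition $\re x_3\in I_\iota$, the terms of $W_j$ have
$\re\omega\in n\Lambda\varrho^j\,[2,\varrho-1]$. Put
$\JJ_j=[n\Lambda\varrho^j,n\Lambda\varrho^{j+1}]$. Call $\omega$ \emph{regular} if
it satisfies~\eqref{omega} and $\re\omega$ is at distance at least $n\Lambda$ from
the endpoints of all the intervals $\pm\JJ_i$. Thus, over $I_\iota$, the terms of
$W_j$ have regular $\omega$ with $\re\omega\in\JJ_j$, and the terms of
$\overline{W_j}$ have regular $\omega$ with $\re\omega\in-\JJ_j$.

Let $\varphi(s)=e^{-n\Lambda s^2}$, and define $\mu_j$ on $\R$ by
\[
\mu_j(-\infty)=0,\qquad
\mu_j'(s)=\frac{\varphi(s)}{2\pi}\int_{\JJ_j}e^{-i\omega's}\dd\omega' .
\]
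The Gaussian $(4\pi n\Lambda)^{-1/2}e^{-(\omega-\omega')^2/(4n\Lambda)}$ has
integral $1$ over $\omega'\in\R$, also for complex $\omega$. Since
$e^{-\Lambda/4}\le\vartheta$, for regular $\omega$ we obtain
\[
\int_\R\mu_j'(s)e^{i\omega s}\dd s
=\frac1{\sqrt{4\pi n\Lambda}}\int_{\JJ_j}e^{-\frac{(\omega-\omega')^2}{4n\Lambda}}\dd\omega'
=\mathbf 1_{\JJ_j}(\re\omega)+O(C^n\vartheta^n).
\]
Taking $\omega=0$ gives $\mu_j(+\infty)=O(C^n\vartheta^n)$. Moreover
$|\mu_j'|\le C^n\varphi$ on $\R$, and $\varphi\ge\varphi(s_0)=\vartheta^n$ on
$[-s_0,s_0]$. Integrating from $-\infty$ for $s\le0$ and from $+\infty$ for
$s>0$, we find
\begin{equation}\label{dom}
|\mu_j|\le C^n\varphi\quad\text{on }[-s_0,s_0].
\end{equation}
Also $\int_{|s|>s_0}\varphi(s)e^{n|s|}\dd s\le C^n\vartheta^n$ when
$\Lambda s_0\ge1$. An integration by parts now gives, for regular $\omega$,
\begin{equation}\label{filter}
\FF\mu_j(\omega)=\mathbf 1_{\JJ_j}(\re\omega)+O(C^n\vartheta^n),\quad
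\FF\overline{\mu_j}(\omega)=\mathbf 1_{-\JJ_j}(\re\omega)+O(C^n\vartheta^n).
\end{equation}
The same tail bound and the formula for the Fourier transform of $\varphi$ give
\begin{equation}\label{base}
\FF\varphi(\omega)=O(C^n\vartheta^n)\quad
\text{if \eqref{omega} holds and }|\re\omega|\ge n\Lambda .
\end{equation}

{\it Step 4. Conclusion.} Define
\[
\mu_\xi=C_3^n\varphi+\sum_j\big(\xi_j^+\mu_j+\xi_j^-\overline{\mu_j}\big).
\]
This function is real for real $\xi$. By~\eqref{dom}, its real part is positive
on $[-s_0,s_0]$ for $|\xi|_\sigma\le1$, if the constant $C_3$ is large.

Consider a term of $W_j$ or of $\overline{W_j}$ on $\Sigma_{2\sigma}$. Where
$\re x_3\in I_\iota$, its multiplier $\FF\mu_\xi(\omega)$ equals $\xi_j^+$ or
$\xi_j^-$, respectively, up to $O(C^n\vartheta^n)$, by~\eqref{filter}
and~\eqref{base}. Elsewhere the multiplier is $O(C^n)$ by~\eqref{omega}, while
the term itself is $O(C^n\vartheta^n)$. In view of~\eqref{terms}, the field
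$\xi+\int\mu_\xi\,\p_sg^s\dd s$ is $O(C^n\vartheta^n)$ on all of
$\Sigma_{2\sigma}$. Hence~\eqref{mu} holds with $\e=C^n\vartheta^n$.

Apply Lemma~\ref{L:shear}, and then Lemma~\ref{L:enl} with~\eqref{low} and
$M=C^n$. For all large $N$ we obtain a non-empty open set of profiles in $E_N$
that have a gate for $E'$ of radius $\sigma-1/M\ge\sigma/2$ and accuracy
$(C_4\sqrt\vartheta)^n$, provided the last number is at most $1$. The constant
$C_4$ does not depend on $\Lambda$. We fix $\Lambda$ so that
$C_4\sqrt\vartheta<1$, and then fix $\sigma$. The accuracy tends to zero as
$n\to\infty$, which is what Step~1 requires.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sat}{\rm(ii)}]
The kicks $K_\xi$ themselves form an $(\HH_0(\KK),1/4,\e)$-gate for every $\e>0$.
We use the following algebraic fact, established in the proof of Theorem~2.3
in~\cite[Section~3]{N20}. Start from the modes with frequencies in $\KK$, and
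repeatedly adjoin a mode that is a linear combination of earlier modes and of
fields $Q(\phi,\psi)$, with $\phi,\psi$ earlier modes. Then every mode is reached
after finitely many steps. By~\eqref{QB}, each step has the form~\eqref{repr}.
Finitely many applications of Lemma~\ref{L:enl} with a large $M$ therefore give
gates for $E_{12}$ of radius at least $1/8$ and of any prescribed accuracy. We may
assume $\sigma_*\le1/8$, so the proof is complete.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{HHLZ26}

\bibitem[AS05]{AS05} A.~Agrachev and A.~Sarychev. Navier--Stokes equations:
controllability by means of low modes forcing. {\it J. Math. Fluid Mech.},
7:108--152, 2005.

\bibitem[AS06]{AS06} A.~Agrachev and A.~Sarychev. Controllability of 2D Euler and
Navier--Stokes equations by degenerate forcing. {\it Comm. Math. Phys.},
265:673--697, 2006.

\bibitem[BDP26]{BDP} R.~Buffe, A.~Duca, and H.~Parada. Global approximate
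controllability for the Navier--Stokes equations with finite-dimensional
localized forces. arXiv:2612.24546.

\bibitem[BG21]{BG} A.~Bouland and T.~Giurgica-Tiron. Efficient universal quantum
compilation: an inverse-free Solovay--Kitaev algorithm. arXiv:2112.02040.

\bibitem[CKV15]{CKV} P.~Constantin, I.~Kukavica, and V.~Vicol. Contrast between
Lagrangian and Eulerian analytic regularity properties of Euler equations.
arXiv:1504.00727.

\bibitem[CL14]{CL} J.-M. Coron and P.~Lissy. Local null controllability of the
three-dimensional Navier--Stokes system with a distributed control having two
vanishing components. {\it Invent. Math.}, 198:833--880, 2014.

\bibitem[Cor92]{C92} J.-M. Coron. Global asymptotic stabilization for controllable
systems without drift. {\it Math. Control Signals Systems}, 5:295--312, 1992.

\bibitem[Cor96]{C96} J.-M. Coron. On the controllability of the 2-D incompressible
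Navier--Stokes equations with the Navier slip boundary conditions. {\it ESAIM
Control Optim. Calc. Var.}, 1:35--75, 1996.

\bibitem[DS13]{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. Dissipative continuous
Euler flows. {\it Invent. Math.}, 193:377--407, 2013.

\bibitem[EM70]{EM} D.~Ebin and J.~Marsden. Groups of diffeomorphisms and the
motion of an incompressible fluid. {\it Ann. of Math.}, 92:102--163, 1970.

\bibitem[HHLZ26]{HHLZ} F.~Huang, J.~Huang, Z.~Liu, and Y.~Zhuo. Optimal numbers of
actuators and outputs for semiglobal stabilization of the three-dimensional
Navier--Stokes equations. arXiv:2612.44243.

\bibitem[HLZZ26]{HLZZ} F.~Huang, Z.~Liu, P.~Zhang, and Y.~Zhuo. Global
controllability of the Navier--Stokes equations with a scalar control.
arXiv:2612.48905.

\bibitem[HMW26]{HMW} V.~Hern\'andez-Santamar\'ia, S.~Majumdar, and Y.~Wu-Zhang.
Global strong solutions of the three-dimensional Cahn--Hilliard--Navier--Stokes
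system via finite-dimensional scalar forcing. arXiv:2610.40898.

\bibitem[Inc13]{In} H.~Inci. On a Lagrangian formulation of the incompressible
Euler equation. arXiv:1301.5994.

\bibitem[Kat72]{K72} T.~Kato. Nonstationary flows of viscous and ideal fluids in
$\R^3$. {\it J. Funct. Anal.}, 9:296--305, 1972.

\bibitem[KL84]{KL} T.~Kato and C.~Y. Lai. Nonlinear evolution equations and the
Euler flow. {\it J. Funct. Anal.}, 56:15--28, 1984.

\bibitem[Ner10]{Ni10} H.~Nersisyan. Controllability of 3D incompressible Euler
equations by a finite-dimensional external force. {\it ESAIM Control Optim. Calc.
Var.}, 16:677--694, 2010.

\bibitem[Ner15]{N15} V.~Nersesyan. Approximate controllability of Lagrangian
trajectories of the 3D Navier--Stokes system by a finite-dimensional force.
{\it Nonlinearity}, 28:825--848, 2015.

\bibitem[Ner20]{N20} V.~Nersesyan. A proof of approximate controllability of the
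3D Navier--Stokes system via a linear test. arXiv:2009.05449.

\bibitem[NR25]{NR} V.~Nersesyan and M.~Rissel. Localized and degenerate controls
for the incompressible Navier--Stokes system. {\it Comm. Pure Appl. Math.}, 78,
2025.

\bibitem[Shi06]{S06} A.~Shirikyan. Approximate controllability of
three-dimensional Navier--Stokes equations. {\it Comm. Math. Phys.},
266:123--151, 2006.

\bibitem[Shn12]{Sh} A.~Shnirelman. On the analyticity of particle trajectories in
the ideal incompressible fluid. arXiv:1205.5837.

\bibitem[Tay96]{T} M.~E. Taylor. {\it Partial Differential Equations III}.
Springer, New York, 1996.

\end{thebibliography}
\end{document}
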